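\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonlinear stability and instability of peakons]{Nonlinear stability and instability of peakons \\ in the $b$-family of Camassa--Holm equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real $b$ and every $1\le p\le\infty$, we decide whether the peakon of the $b$-family is orbitally stable in $L^p(\R)$ among solutions with nonnegative momentum. It is stable if and only if $b\in\{2,3\}$, or $b>1$ and $p=1$. Thus the spectral instability in $L^2(\R)$ found by Lafortune and Pelinovsky is accompanied by nonlinear instability exactly when the equation is not integrable. For $b>1$, $b\neq2,3$, perturbations that are arbitrarily small in $H^1(\R)\cap W^{1,\infty}(\R)$ can make the amplitude arbitrarily large. In $W^{1,1}(\R)$, on the other hand, we prove orbital stability with the optimal H\"older exponent, and asymptotic stability, for every $b>1$. This confirms the threshold $b=1$ observed numerically by Holm and Staley.
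\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the $b$-family of Camassa--Holm equations ($b$-CH),
\begin{equation}\label{bCH}
u_t-u_{xxt}+(b+1)uu_x=bu_xu_{xx}+uu_{xxx},\qquad b\in\R.
\end{equation}
Its two integrable members are the Camassa--Holm (CH) equation, $b=2$ \cite{CH}, and the Degasperis--Procesi (DP) equation, $b=3$ \cite{DP,DHH}. With $\phi(x):=e^{-|x|}$, we understand \eqref{bCH} in the weak form
\begin{equation}\label{weak}
u_t+uu_x+\tfrac14\phi'\ast\left[bu^2+(3-b)u_x^2\right]=0.
\end{equation}
For every $b$ it is solved by the \emph{peakons} $u=c\phi(x-ct)$. The symmetry $u(t,x)\mapsto cu(ct,x)$ allows us to take $c=1$.

The simulations of Holm and Staley \cite{HS} indicated that peakons are stable for $b>1$ and unstable for $b<1$. Stability has been proved in the integrable cases. Constantin and Strauss \cite{CS} obtained orbital stability in $H^1(\R)$ for $b=2$. Lin and Liu \cite{LL} obtained it in $L^2(\R)$ for $b=3$, assuming that the momentum $u-u_{xx}$ is nonnegative. Under the same sign condition, Molinet \cite{M1,M2} proved asymptotic stability for both equations. He also proved a rigidity theorem for localized solutions for all $b\geq1$, and pointed out that orbital stability was available only for $b=2,3$, where suitable conserved energies exist. The nonlinear stability results for other $b$ concern smooth waves, see \cite{HL,LP2,WLW}.

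For peakons with general $b$, the known results are linear. Charalampidis, Parker, Kevrekidis, and Lafortune \cite{CPKL} found bands of unstable eigenvalues, which for $b<1$ persist for more regular eigenfunctions. Lafortune and Pelinovsky \cite{LP} proved that the spectrum of the linearized operator in $L^2(\R)$ is the strip $|\operatorname{Re}\lambda|\le|\frac52-b|$, and that the peakon is linearly unstable in $L^2(\R)$ for every $b$. This analysis was carried over to the Novikov family in \cite{DL}. For $b=2$, Natali and Pelinovsky \cite{NP} proved that the slope of a perturbation grows in the nonlinear evolution, although its $H^1$ norm stays small. The linear theory therefore does not tell us for which $b$ the peakon keeps its shape. \emph{We answer this question for all $b$ and all Lebesgue norms, in the class of solutions with nonnegative momentum.}

In $L^2(\R)$, and likewise in $H^1(\R)$, the peakon turns out to be nonlinearly unstable for every $b\notin\{2,3\}$. This strengthens the instability theorem of \cite{LP} from the linearized to the full equation, for all $b$ for which \cite{CS,LL} leave this possible. The threshold $b=1$ is nevertheless correct if perturbations are measured in $L^1(\R)$: the peakon is then orbitally and asymptotically stable for $b>1$ and unstable for $b\le1$.

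Both statements come from one functional, which is conserved for $b=2,3$. We show that for every $b>1$ it stays bounded by a fixed multiple of its initial value near the peakon. We also show that for $b\ne2,3$ it changes by a definite factor when the peakon passes through a pair of small peakons. A pair of height $\eta$ can then raise the amplitude by an amount of order $\eta$. A train of about $1/\eta$ pairs has an effect of order one, while its $L^p$ norm is of order $\eta^{1-1/p}$.

Section \ref{sec-main} describes the class of solutions and states the theorems. Section \ref{sec-stab} proves stability in $W^{1,1}(\R)$. Section \ref{sec-multi} studies collisions of peakons and proves the instability results. Section \ref{sec-int} treats $b=2,3$ and completes the classification.

\section{Nonlinear evolution}\label{sec-main}

Throughout the paper,
$$
k:=b-1,\qquad h(x):=1-e^{-|x|},
$$
and $C$ denotes positive constants that depend only on $b$ unless stated otherwise. The function $h$ is subadditive. We work in the class
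$$
Y_+:=\{u=\phi\ast\mu:\ \mu\text{ is a finite nonnegative measure on }\R\}.
$$
Here $u-u_{xx}=2\mu$, and $|u_x|\le u\le M$, where $M:=\mu(\R)$ is called the mass. We use the following known result, proved in \cite{GLT} for smooth data and in \cite[Section 2]{M2} in general.

\begin{proposition}\label{prop-wp}
For every $b\in\R$ and $u_0\in Y_+$, equation \eqref{weak} has a unique solution $u\in C(\R,W^{1,1}\cap H^1)$ with $u(0)=u_0$ such that $u(t)=\phi\ast\mu_t\in Y_+$ has bounded mass. The mass is constant in time. If data in $Y_+$ converge in $W^{1,1}$, then the solutions converge in $C([-T,T],W^{1,1})$ for every $T$. If $u_0\in H^\infty$, then $u\in C^1(\R,H^s)$ for every $s$.
\end{proposition}

The next lemma relates the distance from the peakon to the measure $\mu$.

\begin{lemma}\label{lem-norm}
For $u=\phi\ast\mu\in Y_+$ and $c,\xi\in\R$,
\begin{equation}\label{norm}
\|u-M\phi(\cdot-\xi)\|_{W^{1,1}}\le C\int h(x-\xi)\,d\mu\le C\|u-c\phi(\cdot-\xi)\|_{W^{1,1}}.
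\end{equation}
If $u_n\in Y_+$ and $u_n\to\phi$ in $L^p$ with $p<\infty$, then $u_n\to\phi$ in $W^{1,p}$.
\end{lemma}

\begin{proof}
The first inequality follows from $\|\phi(\cdot-x)-\phi(\cdot-\xi)\|_{W^{1,1}}\le Ch(x-\xi)$. If $w=\phi\ast\nu$ and $g$ is bounded and Lipschitz, then
\begin{equation}\label{duality}
\int g\,d\nu=\frac12\int(gw+g'w')\,dx .
\end{equation}
The choice $\nu=\mu-c\delta_\xi$, $g=h(\cdot-\xi)$ gives the second inequality. For the last claim, the measures $\mu_n$ are locally bounded, so $u_n'$ is bounded in $BV_{\rm loc}$ and tends to $\phi'$ in $L^1_{\rm loc}$. Since $|u_n'|\le u_n$, the generalized dominated convergence theorem applies.
\end{proof}

By \eqref{duality}, convergence in $W^{1,1}$ implies narrow convergence of the measures, that is, convergence against bounded continuous functions. For $b>1$, our main tool is the functional
\begin{equation}\label{I}
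I(\mu):=\frac12\iint h(x-y)^k\,d\mu(x)\,d\mu(y).
\end{equation}
It is a known constant of motion for $b=2,3$ \cite{BSS,LS}, and for two peakons with arbitrary $b$ \cite{DHH2,HS}. If $M=1$ and $\xi$ is a median of $\mu$, then
\begin{equation}\label{IH}
\frac14\int h(x-\xi)^k\,d\mu\le I(\mu)\le2^k\int h(x-\xi)^k\,d\mu .
\end{equation}
The lower bound holds because half of the mass lies on the other side of $\xi$ from any given $x$. The upper bound follows from subadditivity.

For a smooth solution with $d\mu_t=\rho(t,x)\,dx$, we put
$$
A(x):=\int_x^\infty e^{x-y}\rho\,dy,\qquad B(x):=\int_{-\infty}^xe^{y-x}\rho\,dy,\qquad R(x):=\int_x^\infty\rho\,dy,
$$
so that $u=A+B$ and $u_x=A-B$. Let $X(t,s)$ be the characteristic with \emph{label} $s$, defined by $X_t=u(t,X)$ and $X(0,s)=s$. Its Jacobian $J:=X_s$ satisfies $(\log J)_t=u_x(t,X)$.

\begin{lemma}\label{lem-char}
For a smooth solution in $Y_+$, the measure $\mu_t$ is the image of $J^{-k}\rho_0(s)\,ds$ under $X(t,\cdot)$, and
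\begin{equation}\label{Req}
R_t+uR_x=kAB .
\end{equation}
For $d>0$,
\begin{equation}\label{diffq}
\frac{u(x+d)-u(x)}{e^d-1}\le A(x)-e^{-d}B(x).
\end{equation}
If $k>0$ and $M=1$, then $I(\mu_{t'})\le e^{3k|t'-t|}I(\mu_t)$.
\end{lemma}

\begin{proof}
Equation \eqref{bCH} reads $\rho_t+u\rho_x+bu_x\rho=0$, so $\rho(t,X)J^b=\rho_0$. Since $(AB)_x=\rho u_x$, it also reads $\rho_t+(u\rho+kAB)_x=0$, which gives \eqref{Req}. Inequality \eqref{diffq} follows from $u(x+d)\le e^dA(x)+e^{-d}B(x)$. Finally, if $M=1$ then $|u_x|\le1$. Hence the logarithms of $J(t,s)$ and of $h(X(t,s)-X(t,s'))$ have time derivatives bounded by $1$ in absolute value, and the last claim follows.
\end{proof}

\begin{definition}\label{def}
The peakon is \emph{orbitally stable in $L^p$} if for every $\varepsilon>0$ there is $\delta>0$ such that every solution with $u_0\in Y_+$ and $\|u_0-\phi\|_{L^p}<\delta$ satisfies
$$
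\inf_{\xi\in\R}\|u(t)-\phi(\cdot-\xi)\|_{L^p}<\varepsilon,\qquad t\ge0.
$$
Otherwise it is \emph{orbitally unstable in $L^p$}.
\end{definition}

Our main result is the following classification.

\begin{theorem}\label{thm-main}
Let $b\in\R$ and $1\le p\le\infty$. The peakon is orbitally stable in $L^p$ if and only if
$$
b\in\{2,3\},\qquad\text{or}\qquad b>1\ \text{ and }\ p=1 .
$$
\end{theorem}

By Lemma \ref{lem-norm}, the same classification holds in $W^{1,p}$ for $p<\infty$, and in particular in $H^1$. For $b>1$ we prove more precise statements in both directions.

\begin{theorem}\label{thm-stab}
Let $b>1$ and $\gamma:=\min\{b-1,\frac1{b-1}\}$. There are $\delta,C>0$ with the following property. If $u_0\in Y_+$ and $\varepsilon:=\|u_0-\phi\|_{W^{1,1}}\le\delta$, then there is a function $\xi(t)$ such that
\begin{equation}\label{orb}
\sup_{t\ge0}\|u(t)-\phi(\cdot-\xi(t))\|_{W^{1,1}}\le C\varepsilon^\gamma .
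\end{equation}
Moreover, $c:=\lim_{t\to\infty}\xi(t)/t$ exists, $|c-1|\le C\varepsilon^{\min\{1,b-1\}}$, and
\begin{equation}\label{asy}
\lim_{t\to\infty}\|u(t)-c\phi(\cdot-\xi(t))\|_{W^{1,1}(\theta t,\infty)}=0\qquad\text{for every }\theta>C\varepsilon^{\min\{1,b-1\}}.
\end{equation}
The exponent $\gamma$ in \eqref{orb} cannot be increased.
\end{theorem}

\begin{theorem}\label{thm-inst}
Let $b>1$, $b\notin\{2,3\}$, and $1<p\le\infty$. For every $\delta>0$ and $\Lambda\ge2$ there is $v_0\in Y_+$, a finite sum of peakons, such that
$$
\|v_0\|_{W^{1,p}}+\|v_0\|_{W^{1,\infty}}<\delta
$$
and the solution with $u_0=\phi+v_0$ satisfies $\lim_{t\to\infty}\|u(t)\|_{L^\infty}>\Lambda$.
\end{theorem}

\begin{remark}
The restriction to $Y_+$ makes the instability statements stronger, since they then hold in any larger class of solutions. By Proposition \ref{prop-wp}, the unstable data in Theorem \ref{thm-main} can also be taken smooth. For the stability statements, nonnegative momentum is a hypothesis, as it is in \cite{LL,M1,M2}. Holm and Staley also observed that for $b>1$ large data resolve into peakons. We prove this only for finite sums of peakons, in Lemma \ref{lem-scatter}.
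\end{remark}

\section{Stability in $W^{1,1}$ for $b>1$}\label{sec-stab}

In this section $k>0$. We first show that $I$ can replace a conserved energy near the peakon, and then deduce Theorem \ref{thm-stab}.

\subsection{Uniform bound on $I$}

\begin{proposition}\label{prop-key}
There are $\delta_1,C>0$ with the following property. For every solution in $Y_+$ with $M=1$ and $I_0:=I(\mu_0)<\delta_1$, one can choose medians $\xi(t)$ of $\mu_t$, $t\ge0$, such that
\begin{gather}
I(\mu_t)\le CI_0,\qquad t\ge0,\label{key1}\\
\int_0^\infty\!\!\int h(x-\xi(t))^b\,e^{-|x-\xi(t)|}\,d\mu_t(x)\,dt\le CI_0.\label{key2}
\end{gather}
Moreover, $u(t,\xi(t))\ge\frac23$, and the function $\xi(t)-\int_0^tu(t',\xi(t'))\,dt'$ is nondecreasing and is $o(t)$ as $t\to\infty$.
\end{proposition}

The mass near the peak is not carried by a fixed set of labels. Characteristics enter from the right, are compressed and gain mass, cross the median, and then expand and leave on the left. The proof bounds the motion of the median by the incoming mass, and the outgoing mass by the motion of the median.

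\begin{proof}
Until the last step we assume that $u$ is smooth and $\rho>0$. Then the median is unique and of class $C^1$. Set
$$
r(t,s):=X(t,s)-\xi(t),\qquad v(t):=\xi'(t)-u(t,\xi(t)),\qquad E(t,s):=\frac{h(r(t,s))}{J(t,s)}.
$$
By Lemma \ref{lem-char} and \eqref{IH},
\begin{equation}\label{IE}
\int h(x-\xi)^k\,d\mu_t=\int E(t,s)^k\rho_0(s)\,ds\quad\text{is comparable to } I(\mu_t).
\end{equation}
Let $f(t,y)$ be the value of $(\xi'-u)\rho$ at $x=\xi(t)+y$. By \eqref{Req},
\begin{equation}\label{flux}
\frac{d}{dt}R(t,\xi(t)+y)=k(AB)(t,\xi(t)+y)-f(t,y).
\end{equation}
For $y=0$ this gives $f(t,0)=\rho v=kAB$, so $v>0$. The label $\sigma(t)$ of the median, defined by $r(t,\sigma(t))=0$, satisfies $J(t,\sigma)\sigma'=v$ and is therefore increasing. More generally, if $f(\cdot,y)>0$, then the labels that cross the level $r=y$ are parametrized by their crossing time $t$, and
\begin{equation}\label{cov}
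J(t,s)^{-k}\rho_0(s)\,ds=f(t,y)\,dt .
\end{equation}

Fix $K\ge2$ with $e^{1-K}\le\frac1{12b}$. By \eqref{IH} there is $\delta_0>0$ such that $I(\mu_t)\le\delta_0$ implies
\begin{equation}\label{boot}
A(\xi),\,B(\xi)\ge\frac13,\qquad u(x)\le\frac1{6b}\ \text{ for }|x-\xi|\ge K,\qquad R(\xi+1)<\frac{e^{-2k}}2 .
\end{equation}
Let $T\ge1$ be an integer, and assume that $I(\mu_t)\le\delta_0$ on $[0,T+1]$. All times in Steps 1--4 lie in this interval, and no constant depends on $T$.

We have $\xi'\ge\frac23$, and hence $\xi'-u\ge\frac12$ for $|x-\xi|\ge K$. Thus the levels $r=K$, $r=0$, and $r=-K$ can only be crossed from right to left. We call $\{0\le r\le K\}$ the \emph{front zone} and $\{-K\le r\le0\}$ the \emph{rear zone}. With $a:=e^{-K}/3$, we have $B\ge a$ in the front zone and $A\ge a$ in the rear zone. Since $0\le R\le1$, equation \eqref{Req} shows that along each characteristic
\begin{equation}\label{AB}
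\int_{\rm front\ zone}A\,dt\le\frac1{ka},\qquad\int_{\rm rear\ zone}B\,dt\le\frac1{ka}.
\end{equation}
Recall that $(\log J)_t=A-B$. If the label $s$ is in the same zone at times $t_1\le t_2$, it follows that
\begin{equation}\label{Jac}
\frac{J(t_2,s)}{J(t_1,s)}\le Ce^{-a(t_2-t_1)}\ \ \text{(front)},\qquad
\frac{J(t_1,s)}{J(t_2,s)}\le Ce^{-a(t_2-t_1)}\ \ \text{(rear)}.
\end{equation}

\smallskip
\emph{Step 1: the incoming mass.} Let $F:=\sup_{y\ge K}\int_0^{T+1}f(t,y)\,dt$, which is finite because the solution is smooth. For $y\ge K$ we have $\rho\le2f$ and $kB\le\frac16$. Writing $A(\xi+y)=\int_y^\infty e^{y-y'}\rho(\xi+y')\,dy'$, we obtain
$$
k\int_0^{T+1}(AB)(t,\xi(t)+y)\,dt\le\frac F3 .
$$
Integration of \eqref{flux} gives $F\le R(0,\xi(0)+K)+F/3$. Using \eqref{IH}, and then \eqref{flux} once more, we get
\begin{equation}\label{in}
F\le CI_0,\qquad R(t,\xi(t)+K)\le CI_0 .
\end{equation}
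Let $S_+$ be the set of labels that visit the front zone, and let $\tau_+(s)$ be the first time at which they do. Either $\tau_+(s)=0$ or $r(\tau_+(s),s)=K$. Hence \eqref{IE}, \eqref{cov}, and \eqref{in} give
\begin{equation}\label{in2}
\int_{S_+}E(\tau_+(s),s)^k\rho_0(s)\,ds\le CI_0 .
\end{equation}

\smallskip
\emph{Step 2: the front zone.} We claim that
\begin{equation}\label{front}
E(t,s)\le CE(\tau_+(s),s)\qquad\text{if $s$ is in the front zone at time $t$.}
\end{equation}
We may assume that $s>\sigma(t)$. For $t'\in[\tau_+(s),t]$, put
$$
x:=X(t',\sigma(t)),\qquad z:=X(t',s),\qquad d:=z-x,\qquad W(t'):=\frac{h(d)}{J(t',s)}.
$$
Both characteristics are in the front zone during this time interval. We have $B(z)\le e^{-d}B(x)+e^dA(x)$, so \eqref{diffq} yields
$$
(\log W)'=\frac{u(z)-u(x)}{e^d-1}-u_x(z)\le A(x)-e^{-d}B(x)+B(z)\le(1+e^K)A(x).
$$
By \eqref{AB}, $W(t)\le CW(\tau_+(s))$. Since $W(t)=E(t,s)$ and $W(\tau_+(s))\le E(\tau_+(s),s)$, the claim follows.

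\smallskip
\emph{Step 3: the motion of the median.} For $0\le n\le T-1$, let
$$
\ell_n:=\int_n^{n+1}v\,dt,\qquad S_n:=[\sigma(n+1),\sigma(n+2)].
$$
Take $s\in S_n$. Along its characteristic, $R\ge\frac12$ at time $n+2$, and $R'=kAB\le kR$. Hence $R\ge e^{-2k}/2$ at time $n$, and \eqref{boot} shows that $0<r(n,s)<1$. Since $|(\log J)_t|\le1$, we also have
$$
\ell_n=\int_n^{n+1}J(t,\sigma(t))\sigma'(t)\,dt\le e\int_{\sigma(n)}^{\sigma(n+1)}J(n,s')\,ds'\le e\,r(n,s).
$$
By \eqref{cov} and \eqref{boot}, the mass of $S_n$ at time $n$ satisfies
$$
\int_{S_n}J(n,s)^{-k}\rho_0\,ds\ge e^{-2k}\int_{n+1}^{n+2}k(AB)(t,\xi(t))\,dt\ge\frac{ke^{-2k}}9 .
$$
Therefore $\ell_n^k\le C\int_{S_n}E(n,s)^k\rho_0\,ds$. The sets $S_n\subset S_+$ have disjoint interiors, so \eqref{front} and \eqref{in2} give
\begin{equation}\label{ell}
\sum_{n=0}^{T-1}\ell_n^k\le CI_0 .
\end{equation}

\smallskip
\emph{Step 4: the rear zone.} Suppose that the label $s$ is in the rear zone, and put $d:=-r(t,s)$. Then $d'=u(\xi)-u(X)+v$, and by \eqref{diffq},
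$$
E_t=\left[\frac{u(\xi)-u(X)}{e^d-1}-u_x(X)\right]E+\frac{ve^{-d}}J\le B(X)E+\frac vJ .
$$
Let $\tau=\tau_-(s)$ be the first time at which $s$ is in the rear zone, and suppose that $\tau\in[n,n+1)$ with $n\le T-1$. Gronwall's inequality, \eqref{AB}, and \eqref{Jac} show that, as long as $t\le T$ and $s$ stays in this zone,
\begin{equation}\label{rear}
E(t,s)\le CE(\tau,s)+\frac{CL_n}{J(\tau,s)},\qquad L_n:=\sum_{j=n}^{T-1}e^{-a(j-n)}\ell_j .
\end{equation}
We have $\sum_nL_n^k\le C\sum_n\ell_n^k$, by Young's convolution inequality if $k\ge1$ and by subadditivity of $x^k$ if $k<1$.

The term $E(\tau,s)$ in \eqref{rear} vanishes unless $\tau=0$. By \eqref{cov}, the integral of $J(\tau,s)^{-k}\rho_0$ over the labels with $\tau\in[n,n+1)$ is at most $1+k$. Let $E_*(s)$ be the supremum of $E(t,s)$ over the times $t\le T$ at which $|r(t,s)|\le K$, with $E_*(s)=0$ if there are none. Combining \eqref{in2}--\eqref{rear}, we obtain
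\begin{equation}\label{Estar}
\int E_*(s)^k\rho_0(s)\,ds\le CI_0 .
\end{equation}
A label that crosses $r=-K$ satisfies $J^{-1}\le E_*/h(K)$ at that moment. Hence $\int_0^Tf(t,-K)\,dt\le CI_0$ by \eqref{cov}, and \eqref{flux} gives
\begin{equation}\label{out}
1-R(t,\xi(t)-K)\le CI_0,\qquad t\le T .
\end{equation}

\smallskip
\emph{Step 5: the global bounds.} By \eqref{IE}, \eqref{in}, \eqref{Estar}, and \eqref{out}, we have $I(\mu_t)\le C_1I_0$ on $[0,T]$, with $C_1\ge1$ independent of $T$. Choose $\delta_1:=\delta_0e^{-6k}/C_1$. By Lemma \ref{lem-char}, the bound $I\le\delta_0$ holds on $[0,2]$, and if it holds on $[0,T+1]$, then it holds on $[0,T+2]$. By induction, \eqref{key1} and all the estimates above hold for every $T$. The assertion about $\xi$ follows from $v>0$ and \eqref{ell}, which give $\int_0^Tv\,dt\le CT^{\max\{0,1-1/k\}}$.

We turn to \eqref{key2}. If $s$ is in the front zone at times $t_1\le t_2$, we integrate \eqref{Jac} over the labels in $[\sigma(t_2),s]$ and obtain $r(t_2,s)\le Ce^{-a(t_2-t_1)}r(t_1,s)$. In the rear zone we integrate over $[s,\sigma(t_1)]$ and obtain $|r(t_1,s)|\le Ce^{-a(t_2-t_1)}|r(t_2,s)|$. Thus the integral of $|r(t,s)|$ over the time spent in the two zones is at most $C$. Since $b=k+1$, \eqref{Estar} bounds the part of \eqref{key2} with $|x-\xi|\le K$.

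The part with $x-\xi\ge K$ is bounded by \eqref{in}, because $\rho\le2f$ there. For the remaining part, set $F_-:=\sup_{y\le-K}\int_0^Tf(t,y)\,dt$. The argument of Step 1, with $A$ and $B$ interchanged, gives $F_-\le1-R(T,\xi(T)-K)+F_-/3$. So $F_-\le CI_0$ by \eqref{out}, and \eqref{key2} follows.

\smallskip
\emph{Step 6: general data.} Convolve $\mu_0$ with Gaussians of variance tending to zero. The resulting solutions are smooth with positive density. By Proposition \ref{prop-wp}, their measures converge narrowly to $\mu_t$ for each $t$, and the solutions converge uniformly. Their medians are nondecreasing in $t$ and bounded for each $t$. By Helly's theorem, a subsequence converges pointwise to a function $\xi(t)$, which is a median of $\mu_t$. All the bounds pass to the limit, with Fatou's lemma used for \eqref{key2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-stab}}

Since $\int u_0\,dx=2M$, we have $|M-1|\le\varepsilon/2$. By scaling we may therefore assume that $M=1$. From \eqref{norm} and Jensen's inequality we get $I_0\le C\varepsilon^{\min\{1,k\}}$. From \eqref{IH} and \eqref{key1} we get
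$$
\int h(x-\xi(t))\,d\mu_t\le CI_0^{\min\{1,1/k\}}.
$$
Together with \eqref{norm}, this proves \eqref{orb}. The optimality of $\gamma$ is shown in Remark \ref{rem-sharp}.

For \eqref{asy} we combine \eqref{key2} with an almost monotonicity argument in the style of Martel and Merle \cite{MM}, as was done for peakons in \cite{M1,M2}. If $\psi$ and $\psi'$ are bounded and continuous, then
\begin{equation}\label{weakmu}
\frac d{dt}\int\psi\,d\mu_t=\iint e^{-|y-z|}\Big[\psi'(y)+k\,\mathbf 1_{y<z}\big(\psi(z)-\psi(y)\big)\Big]d\mu_t(y)\,d\mu_t(z).
\end{equation}
For smooth solutions this is \eqref{Req}, and the general case follows by approximation. Let $c(t):=\mu_t([\xi(t)-1,\xi(t)+1])$, so that $1-CI_0\le c(t)\le1$.

\smallskip
\emph{Convergence near the peak.} Let $t_n\to\infty$. By \eqref{key2} there are $t_n'$ with $t_n'-t_n\to0$ at which the inner integral in \eqref{key2} tends to zero. Along a subsequence, $\mu_{t_n'}(\xi(t_n')+\cdot)$ then converges vaguely to a multiple of $\delta_0$ of mass greater than $\frac12$. By \eqref{weakmu}, $\mu_{t_n}(\xi(t_n')+\cdot)$ has the same limit, which forces $\xi(t_n)-\xi(t_n')\to0$. Hence
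\begin{equation}\label{vague}
\mu_t(\xi(t)+\cdot)-c(t)\delta_0\to0\qquad\text{vaguely as }t\to\infty .
\end{equation}

\smallskip
\emph{Almost monotonicity.} Take $\psi(x):=(1+e^{-x/2})^{-1}$. Then $0<\psi'(x)\le e^{-|x|/2}$ and $\psi'(y)\le e^{|y-z|/2}\psi'(z)$. The integrand in \eqref{weakmu} is therefore at most $C\min\{\psi'(y),\psi'(z)\}$, and the same holds for translates of $\psi$. Let $Z(t)$ be a line of slope $\theta_0$. Splitting the integral according to whether $|z-\xi(t)|\le1$, we find
$$
\frac d{dt}\int\psi(x-Z)\,d\mu_t\le Ce^{-|\xi-Z|/2}+(C_2I_0-\theta_0)\int\psi'(x-Z)\,d\mu_t .
$$
We choose $\theta_0:=C_2I_0$, which is at most $\frac12$ if $\delta$ is small. Then $\xi-Z$ increases at rate at least $\frac16$. Consequently, if $|\xi-Z|\ge D$ on $[t_1,t_2]$, then
\begin{equation}\label{mono}
\int\psi(x-Z(t_2))\,d\mu_{t_2}\le\int\psi(x-Z(t_1))\,d\mu_{t_1}+Ce^{-D/2}.
\end{equation}

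First apply \eqref{mono} on $[0,t]$ to the line with $Z(t)=\xi(t)+D$. Since $Z(0)\to\infty$ as $t\to\infty$, we get $\limsup_{t\to\infty}\mu_t((\xi(t)+D,\infty))\le Ce^{-D/2}$. Together with \eqref{vague}, this shows that $\mu_t((\xi(t)+1,\infty))\to0$.

Next let $c:=\liminf_{t\to\infty}c(t)$, and choose $t_n\to\infty$ with $c(t_n)\to c$. Apply \eqref{mono} on $[t_n,\infty)$ to the line with $Z(t_n)=\xi(t_n)-D$. By what we have just proved, the right-hand side is at most $c+o(1)+Ce^{-D/2}$ as $n\to\infty$. Letting $n\to\infty$ and then $D\to\infty$, we obtain
$$
\limsup_{t\to\infty}\mu_t((\theta_1t,\infty))\le c\qquad\text{for every }\theta_1>\theta_0 .
$$
Given $\theta>\theta_0$, take $\theta_0<\theta_1<\min\{\theta,\frac23\}$. For large $t$, the interval $[\xi-1,\xi+1]$ lies in $(\theta_1t,\infty)$. Hence $c(t)\to c$, and by \eqref{vague},
$$
\int_{x>\theta_1t}h(x-\xi(t))\,d\mu_t\to0 .
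$$
The mass in $x\le\theta_1t$ contributes $O(e^{-(\theta-\theta_1)t})$ to the norm in \eqref{asy}. So \eqref{asy} follows from \eqref{norm}. Finally, $u(t,\xi(t))\to c$, and the last assertion of Proposition \ref{prop-key} gives $\xi(t)/t\to c$. \qed

\section{Time evolution of multi-peakons}\label{sec-multi}

A sum $u=\sum_{j=1}^Nm_j(t)\phi(x-x_j(t))$ with $x_1<\dots<x_N$ and $m_j>0$ solves \eqref{weak} if
\begin{equation}\label{ode}
x_j'=\sum_im_ie^{-|x_j-x_i|},\qquad m_j'=km_j\sum_i\sgn(x_j-x_i)\,m_ie^{-|x_j-x_i|},
\end{equation}
see \cite{DHH2,HS}. Write $d_j:=x_{j+1}-x_j$. The mass $\sum m_j$ is conserved, and $\log m_j$ and $\log d_j$ have bounded derivatives. Hence the solutions are global and keep their order and signs. For $N=2$, one checks from \eqref{ode} that
\begin{equation}\label{two}
m_1m_2\,h(d_1)^k=\text{const},\qquad d_1'=(m_2-m_1)h(d_1).
\end{equation}

\subsection{Instability for $b\le1$}

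This case is an elementary consequence of \eqref{two}.

\begin{lemma}\label{lem-low}
If $b\le1$, then the peakon is orbitally unstable in $L^p$ for all $1\le p\le\infty$.
\end{lemma}

\begin{proof}
Take a two-peakon solution with $m_1+m_2=1$, $m_2>m_1$, and $m_1m_2=\frac29h(d_1)^{-k}$. Since $k\le0$, we have $m_2-m_1\ge\frac13$ at all times. By \eqref{two}, $d_1\to0$ as $t\to-\infty$, so that $u(t,x_2(t)+\cdot)\to\phi$ in every $L^p$. As $t\to+\infty$, we have $d_1\to\infty$ and $(m_1,m_2)\to(\frac13,\frac23)$. The distance from the translates of $\phi$ is then bounded below. Starting this solution at a large negative time proves the lemma.
\end{proof}

\subsection{Scattering for $b>1$}

From now on $k>0$. The next lemma does not require integrability. It is an analogue of Moser's theorem for the Toda lattice \cite{Moser}.

\begin{lemma}\label{lem-scatter}
For every solution of \eqref{ode} there are $0<c_1^+<\dots<c_N^+$, real numbers $y_j^+$, and $\beta>0$ such that
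$$
m_j(t)=c_j^++O(e^{-\beta t}),\qquad x_j(t)=c_j^+t+y_j^++O(e^{-\beta t}),\qquad t\to+\infty .
$$
The analogous statement holds as $t\to-\infty$, with $c_1^->\dots>c_N^->0$. The amplitude $m_N$ is nondecreasing.
\end{lemma}

\begin{proof}
The sums $R_j:=\sum_{l>j}m_l$ satisfy
$$
R_j'=k\sum_{i\le j<l}m_im_le^{x_i-x_l}\ge0 .
$$
Hence $m_j\to c_j\ge0$, $c_N>0$, and $\int_0^\infty m_jm_{j+1}e^{-d_j}dt<\infty$. With $B_j:=\sum_{i<j}m_ie^{x_i-x_j}$, system \eqref{ode} gives
$$
\big(\log[m_jh(d_j)^k]\big)'=kB_jh(d_j)-km_je^{-d_j}.
$$
If $c_{j+1}>0$, then the last term is integrable on $(0,\infty)$, and so $c_j>0$. Thus all $c_j$ are positive, and all $e^{-d_j}$ are integrable. Since $d_j$ is Lipschitz, $d_j\to\infty$. Since $d_j'\to c_{j+1}-c_j$, we have $c_j\le c_{j+1}$.

Suppose that $c_i=\dots=c_l$ is a maximal block of equal limits with $i<l$. The gaps that separate it from the other peakons grow linearly, so $R_{i-1}$ and $R_l$ converge exponentially fast. Since $R_i$ and $R_{l-1}$ are nondecreasing,
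$$
m_i=R_{i-1}-R_i\ge c_i-O(e^{-\beta t}),\qquad m_l=R_{l-1}-R_l\le c_l+O(e^{-\beta t}).
$$
Therefore $(x_l-x_i)'$ is bounded above by an integrable function, which contradicts $x_l-x_i\to\infty$. So the limits are distinct, all gaps grow linearly, and the expansions follow from \eqref{ode}. The symmetry $(t,x)\mapsto(-t,-x)$ gives the statement for $t\to-\infty$.
\end{proof}

\begin{remark}\label{rem-sharp}
We can now show that $\gamma$ in \eqref{orb} is optimal. By \eqref{norm}, the $W^{1,1}$ distance of a two-peakon solution from the translates of $\phi$ is at least $C^{-1}\min\{m_1,m_2\}h(d_1)$. If $k\le1$, take $u_0=\frac12\phi+\frac12\phi(\cdot-\varepsilon)$. Then \eqref{two} gives $c_1^+\ge C^{-1}\varepsilon^k$. If $k\ge1$, take $u_0=\phi+\varepsilon\phi(\cdot-1)$. At some positive time $m_1=m_2$, and then \eqref{two} gives $h(d_1)\ge C^{-1}\varepsilon^{1/k}$. In both cases $\|u_0-\phi\|_{W^{1,1}}\le C\varepsilon$.
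\end{remark}

\subsection{Inelastic collisions of three peakons}

By \eqref{two}, two peakons merely exchange their amplitudes. For three peakons the situation is different.

\begin{lemma}\label{lem-three}
Let $b>1$ and $b\notin\{2,3\}$. For every sufficiently small $\eta>0$ there is a three-peakon solution with
$$
c_1^-=1,\qquad c_2^-+c_3^-\le C\eta,\qquad c_3^+\ge1+\eta .
$$
\end{lemma}

\begin{proof}
We work with $M=1$ and rescale at the end. Put $\alpha_j:=h(d_j)$ and $\alpha:=h(d_1+d_2)=\alpha_1+\alpha_2-\alpha_1\alpha_2$. Then
$$
I=m_1m_2\alpha_1^k+m_2m_3\alpha_2^k+m_1m_3\alpha^k .
$$
When we differentiate, the two-body terms cancel as in \eqref{two}. What remains is $I'=km_1m_2m_3\Theta$, where
$$
\Theta=(1-\alpha_1)(\alpha_2^k-\alpha_2\alpha^{k-1})-(1-\alpha_2)(\alpha_1^k-\alpha_1\alpha^{k-1}).
$$
The ratio $q:=\alpha_2/\alpha$ satisfies $|q^k-q|\le(k+1)(1-q)$ and $0\le1-q\le1-\alpha_2$. Hence $|\Theta|\le(k+2)(1-\alpha_2)\alpha^k$. Since $m_1m_3\alpha^k\le I$ and $(\log m_3)'\ge km_2(1-\alpha_2)$, we obtain the first of the bounds
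\begin{equation}\label{tail}
|(\log I)'|\le(k+2)(\log m_3)',\qquad|(\log I)'|\le-(k+2)(\log m_1)'.
\end{equation}
The second follows by symmetry.

Now write $d_j=\epsilon z_j$, and recall that $R_1=m_2+m_3$ and $R_2=m_3$. As $\epsilon\to0$, system \eqref{ode} converges smoothly to
$$
R_j'=kR_j(1-R_j),\qquad z_j'=(2R_j-1)z_j,\qquad j=1,2 .
$$
For $0<\omega<1$ and $Z_1,Z_2>0$, the limit system has the solution
$$
R_1=\frac{e^{kt}}{1+e^{kt}},\qquad R_2=\frac{\omega^ke^{kt}}{1+\omega^ke^{kt}},\qquad z_j=Z_j\big[R_j(1-R_j)\big]^{-1/k}.
$$
Consider the solution of \eqref{ode} with the same values of $R_j$ and $z_j$ at $t=0$. On bounded time intervals, $\epsilon^{-k}I$ converges to
$$
m_1m_2z_1^k+m_2m_3z_2^k+m_1m_3(z_1+z_2)^k,
$$
evaluated on the solution of the limit system. The limits of this expression as $t\to\pm\infty$ are
$$
I_-=(1-\omega^k)Z_1^k+(\omega Z_1+Z_2)^k,\qquad I_+=(1-\omega^k)Z_2^k+(Z_1+\omega Z_2)^k .
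$$
By \eqref{tail}, $|\log I(+\infty)-\log I(t_0)|\le(k+2)|\log m_3(t_0)|$, and there is a similar bound at $-\infty$ in terms of $m_1(-t_0)$. In the limit system, $m_3(t_0)$ and $m_1(-t_0)$ tend to $1$ as $t_0\to\infty$. Letting first $\epsilon\to0$ and then $t_0\to\infty$, we conclude that
$$
I(\pm\infty)=\epsilon^k(I_\pm+o(1)),\qquad\epsilon\to0 .
$$

By Lemma \ref{lem-scatter}, $I(\pm\infty)=\sum_{i<j}c_i^\pm c_j^\pm$. Let $\nu_+:=1-c_3^+$ and $\nu_-:=1-c_1^-$. Then $\nu_\pm(1-\nu_\pm)\le I(\pm\infty)\le\nu_\pm$. For small $\epsilon$ we also have $\nu_\pm\le\frac12$, by the monotonicity of $m_3$ and $m_1$. Hence $\nu_\pm=\epsilon^k(I_\pm+o(1))$, and
\begin{equation}\label{gain}
c_3^+/c_1^-=1+(I_--I_+)\epsilon^k+o(\epsilon^k).
\end{equation}
For $Z_1=1$ and $Z_2\to0$,
$$
I_+-I_-=(1-\omega^k)Z_2^k+k(\omega-\omega^{k-1})Z_2+O(Z_2^2).
$$
If $k<1$, the first term dominates. If $k>1$ and $k\ne2$, the second term is nonzero and dominates. So we can fix the parameters with $I_+\ne I_-$. Interchanging $Z_1$ and $Z_2$ interchanges $I_+$ and $I_-$, so we may assume that $I_->I_+$. The lemma follows from \eqref{gain} with $\eta:=\frac12(I_--I_+)\epsilon^k$, after rescaling the solution so that $c_1^-=1$.
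\end{proof}

Note that $\Theta$ vanishes identically for $k=1$ and $k=2$, in agreement with integrability.

\subsection{Proof of Theorem \ref{thm-inst}}

We first show that collisions can be arranged one after another.

\begin{lemma}\label{lem-glue}
Let $U$ be an $N$-peakon solution and $V$ a three-peakon solution with $c_N^+(U)=c_1^-(V)$, and let $c'<c_3^+(V)$. For all large $T$ there is an $(N+2)$-peakon solution with $c_{N+2}^+>c'$ whose data at $t=0$ behave as follows as $T\to\infty$. The first $N$ positions and amplitudes converge to those of $U(0)$. The last two amplitudes converge to $c_2^-(V)$ and $c_3^-(V)$. The last two gaps tend to infinity.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $U$ and $V$. Let $c:=c_N^+(U)$. Translate $V$ in time so that its last amplitude at $t=0$ exceeds $c'$. Then translate it in space so that $y_1^-(V)=y_N^+(U)$, and set $V_T(t,x):=V(t-2T,x-2cT)$. By Lemma \ref{lem-scatter}, there is $\beta>0$ such that the following holds for $0\le t\le2T$. The gaps of $U$ are at least $\beta t-C$, and the gaps of $V_T$ are at least $\beta(2T-t)-C$. At $t=T$, the last peakon of $U$ and the first peakon of $V_T$ agree up to $O(e^{-\beta T})$.

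Define an approximate solution as follows. On $[0,T)$, take $U$ together with the last two peakons of $V_T$. On $[T,2T]$, take the first $N-1$ peakons of $U$ together with $V_T$. On each interval the two groups are at distance at least $\beta T-C$, so \eqref{ode} holds up to an error $O(e^{-\beta T})$. The jump at $t=T$ is of the same size. All interaction factors $e^{x_i-x_j}$, $i<j$, are bounded by $Cg(t)$, where
$$
g(t):=e^{-\beta t}+e^{-\beta(2T-t)}.
$$

Take the exact solution that coincides with the approximate one at $t=T$. Let $(\Delta x,\Delta m)$ be their difference, and let $w:=|\Delta x|+|\Delta m|$. As long as $w\le1$,
$$
|\Delta m'|+|\Delta x'-\Delta m|\le Cg(t)w+Ce^{-\beta T}.
$$
Integrating twice from $T$, we get
$$
w(t)\le CT^2e^{-\beta T}+C\left|\int_T^t(1+|t-t'|)g(t')w(t')\,dt'\right| .
$$
Here $1+|t-t'|\le1+\min\{t',2T-t'\}$, and the integral of $(1+\min\{t',2T-t'\})g(t')$ over $[0,2T]$ is bounded independently of $T$. Gronwall's inequality gives $w=O(T^2e^{-\beta T})$ on $[0,2T]$. At $t=0$ this proves the claims about the data. At $t=2T$ it gives $m_{N+2}>c'$, and $m_{N+2}$ is nondecreasing.
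\end{proof}

Fix a small $\eta>0$, and start with the single peakon $U_0=\phi(x-t)$. Suppose that $U_n$ has been constructed and that its largest outgoing amplitude $c^{(n)}$ is at most $2\Lambda$. Apply Lemma \ref{lem-glue} to $U_n$ and the solution from Lemma \ref{lem-three} rescaled by $c^{(n)}$. This gives $U_{n+1}$ with
$$
c^{(n+1)}>(1+\eta/2)\,c^{(n)}.
$$
The initial data of $U_{n+1}$ differ from those of $U_n$ by an arbitrarily small change in the existing peakons, and by two new remote peakons of amplitude at most $C\Lambda\eta$.

After $n\le C\eta^{-1}\log\Lambda$ steps we have $c^{(n)}>2\Lambda$. By a translation and a scaling, both as close to the identity as we wish, we make the first initial peakon equal to $\phi$. Then $u_0=\phi+v_0$, where $v_0$ is a sum of $2n$ peakons of amplitude at most $C\Lambda\eta$ at mutual distances at least $1$. Hence
$$
\|v_0\|_{L^\infty}\le C\Lambda\eta,\qquad\|v_0\|_{L^1}\le C\Lambda\log\Lambda,\qquad|v_0'|\le v_0 .
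$$
By interpolation, $\|v_0\|_{W^{1,p}}+\|v_0\|_{W^{1,\infty}}=O(\eta^{1-1/p})$ for fixed $\Lambda$. This is less than $\delta$ for small $\eta$. By Lemma \ref{lem-scatter}, $\|u(t)\|_{L^\infty}$ tends to the largest outgoing amplitude, which exceeds $\Lambda$. \qed

\section{The integrable cases}\label{sec-int}

It remains to prove stability in every $L^p$ for $k\in\{1,2\}$. For $p=2$ this is due to \cite{CS,LL}. We use the known fact that for $k=1$ \cite{BSS} and $k=2$ \cite{LS}, system \eqref{ode} conserves
\begin{equation}\label{Mn}
\sum_{i_1<\dots<i_n}m_{i_1}\cdots m_{i_n}\prod_{j=1}^{n-1}h(x_{i_{j+1}}-x_{i_j})^k,\qquad1\le n\le N;
\end{equation}
see also the survey \cite{LS2}. For $\mu=\sum m_j\delta_{x_j}$, define the matrix
$$
G_{ij}:=\sqrt{m_im_j}\,\kappa(x_i-x_j),\qquad\kappa(x):=e^{-x/2}\big(1-\mathbf 1_{x<0}\,h(x)^k\big).
$$
After conjugation by $\operatorname{diag}(e^{x_i/2})$, the matrix $[\kappa(x_i-x_j)]$ has ones on and below the diagonal. Subtracting consecutive rows shows that the principal minors of $G$ are the terms in \eqref{Mn}. Hence the eigenvalues of $G$ are conserved.

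The kernel $\kappa$ is continuous, $\kappa(0)=1$, and $e^{-|x|/2}\le\kappa(x)\le2e^{-|x|/2}$. We have $\kappa=\kappa_1\ast\kappa_2$, where $\kappa_1=e^{-x/2}\mathbf 1_{x>0}$ and
$$
\kappa_2=e^{x/2}\mathbf 1_{x<0}\quad(k=1),\qquad\kappa_2=2\big(e^{x/2}\mathbf 1_{x<0}\big)\ast\big(e^{3x/2}\mathbf 1_{x<0}\big)\quad(k=2).
$$
Convolutions of one-sided exponentials are P\'olya frequency functions \cite{Karlin}. So all minors of $G$ are nonnegative, and its eigenvalues satisfy $\lambda_1\ge\lambda_2\ge\dots\ge0$.

\begin{lemma}\label{lem-spec}
Let $1\le p\le\infty$. For a sequence of multi-peakons $u_n=\phi\ast\mu_n$, the following are equivalent:
\begin{itemize}
\item[(a)] $\inf_\xi\|u_n-\phi(\cdot-\xi)\|_{L^p}\to0$;
\item[(b)] $\lambda_1\to1$ and $\|(\lambda_j)_{j\ge2}\|_{\ell^p}\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $|\mu|_p$ be the $\ell^p$ norm of the sequence $\mu([j,j+1))$, $j\in\mathbb Z$. It is comparable to $\|\phi\ast\mu\|_{L^p}$. We write $\mathcal S_p$ for the Schatten classes and use two standard facts \cite{Simon}. The first is Weyl's inequality $\lambda_1\cdots\lambda_l\le s_1\cdots s_l$, where $s_j$ are the singular values. The second is that if nonincreasing nonnegative sequences satisfy $a_1\cdots a_l\le a_1'\cdots a_l'$ for all $l$, then $\|a\|_{\ell^p}\le\|a'\|_{\ell^p}$.

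\smallskip
\emph{Upper bounds.} We factor $G=PQ$ through $L^2(\R)$, where
$$
(Pg)_i=\sqrt{m_i}\,(\kappa_1\ast g)(x_i),\qquad Qw=\sum_j\sqrt{m_j}\,w_j\,\kappa_2(\cdot-x_j).
$$
Then
\begin{equation}\label{schatten}
\|P\|_{\mathcal S_{2p}}+\|Q\|_{\mathcal S_{2p}}\le C|\mu|_p^{1/2}.
\end{equation}
For $p=1$ this is a computation of Hilbert--Schmidt norms, and for $p=\infty$ it is Schur's test. The general case follows by interpolation, since $P$ and $Q$ depend linearly on the sequence $\mu([j,j+1))^{1/2}$ once the normalized restrictions of $\mu$ to these intervals are fixed.

Suppose that the restriction of $\mu_n$ to a fixed bounded interval converges narrowly to $c\delta_0$ with $c>0$, and that the rest of $\mu_n$ tends to zero in $|\cdot|_p$. We apply \eqref{schatten} to the rest. On the bounded interval, replacing every $x_i$ by $0$ changes $P$ and $Q$ by $o(1)$ in $\mathcal S_2$. Thus $G$ differs by $o(1)$ in $\mathcal S_p$ from a nonnegative symmetric matrix of rank one whose norm tends to $c$. It follows that $s_1\to c$, $\lambda_1\to c$, and $\|(s_j)_{j\ge2}\|_{\ell^p}\to0$. Weyl's inequality gives $\lambda_2\cdots\lambda_l\le2s_2\cdots s_l$ for large $n$. Hence
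\begin{equation}\label{direct}
\lambda_1\to c,\qquad\|(\lambda_j)_{j\ge2}\|_{\ell^p}\to0 .
\end{equation}

If (a) holds, then after translation $\mu_n\to\delta_0$ vaguely. The restriction of $\mu_n$ to $[-1,1]$ then generates a function that tends to $\phi$ in $L^p$, so the rest tends to zero in $|\cdot|_p$. Thus \eqref{direct} with $c=1$ gives (b).

\smallskip
\emph{Lower bounds.} Let $\Omega_1,\dots,\Omega_l$ be disjoint intervals such that $\det[\kappa(y_i-y_j')]\ge\vartheta$ for all $y_i,y_i'\in\Omega_i$. The $l$-th compound matrix of $G$ has nonnegative entries and spectral radius $\lambda_1\cdots\lambda_l$. Its principal submatrix indexed by $\Omega_1\times\dots\times\Omega_l$ dominates, entry by entry, a nonnegative matrix of rank one with trace $\vartheta\prod\mu(\Omega_i)$. By the Perron--Frobenius theorem,
\begin{equation}\label{lower}
\lambda_1\cdots\lambda_l\ge\vartheta\prod_{i=1}^l\mu(\Omega_i).
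\end{equation}
For unit intervals at mutual distances at least $10$, diagonal dominance allows $\vartheta=2^{-l}$.

Assume (b). By \eqref{schatten} and by \eqref{lower} with $l=1$, the quantity $|\mu_n|_\infty$ is bounded above and below by positive constants. After translation, $\Omega:=[0,1)$ has mass at least $C^{-1}$. Split the intervals $[j,j+1)$ at distance at least $10$ from $\Omega$ into eleven families according to $j$ modulo $11$. Let $a_1\ge a_2\ge\cdots$ be the masses in one family. Applying \eqref{lower} to $\Omega$ and the $l$ heaviest members of the family gives
$$
a_1\cdots a_l\le C^l\lambda_2\cdots\lambda_{l+1}.
$$
So the part of $\mu_n$ outside $[-10,11)$ tends to zero in $|\cdot|_p$.

Along a subsequence, the remaining part converges narrowly to a nonzero measure. Suppose that its support contains two points $y_1<y_2$. Since $\det[\kappa(y_i-y_j)]=h(y_2-y_1)^k>0$, we can apply \eqref{lower} to small intervals around these points. This bounds $\lambda_1\lambda_2$ from below and contradicts (b). Hence the limit is a point mass, which has mass $1$ by \eqref{direct}. Since every subsequence has such a further subsequence, (a) follows.
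\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $b\in\{2,3\}$, and suppose that the peakon is unstable in $L^p$. Then there are data $u_n(0)\to\phi$ in $L^p$ and times $t_n$ at which $u_n(t_n)$ stays at a fixed positive distance from the translates of $\phi$. Multi-peakons are dense in $Y_+$ in the norm of $W^{1,1}$, which embeds into $L^p$. By Proposition \ref{prop-wp} we may therefore assume that each $u_n$ is a multi-peakon. This contradicts Lemma \ref{lem-spec}, because the eigenvalues are conserved.

For $b>1$ and $p=1$, stability follows from Theorem \ref{thm-stab} and Lemma \ref{lem-norm}. For $b\le1$, instability is Lemma \ref{lem-low}. For $b>1$, $b\notin\{2,3\}$, and $p>1$, it follows from Theorem \ref{thm-inst}, because $|u_x|\le u$ implies $\|u\|_{L^p}\ge\|u\|_{L^\infty}\|\phi\|_{L^p}$.
\end{proof}

\end{document}
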